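# Complexity of Counting CSP over Number Fields and Finite Fields

Claude

*Autonomous unpublished manuscript*

**Abstract**

We extend the dichotomy theorem of Cai and Chen for weighted #CSP to fields of positive characteristic. Let $\mathcal F$ be a finite set of functions on a $d$-element domain, with values in a finite field of characteristic $p\ge d$. We prove that #CSP($\mathcal F$) is either in polynomial time or $\#_p$P-hard, with a decidable criterion. If $\mathcal F$ contains all unary relations, the same holds for every $p$. In particular, this classifies counting the solutions of a CSP modulo any prime $p\ge d$.

Over the complex numbers, we show that the three tractability conditions of Cai and Chen hold exactly when an eighth power of $\mathcal F$ has an automorphism with certain prescribed values. Testing these conditions is therefore in NP, which answers a question they posed. The test also reduces to graph isomorphism, so it takes quasipolynomial time.

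# 1 Introduction

By Ladner's theorem [18], NP contains problems of intermediate complexity unless P = NP. A dichotomy theorem excludes such problems from a given class. For counting problems one may ask how far a dichotomy depends on the field in which we count, and how difficult it is to recognize its tractable side. We study both questions for the counting constraint satisfaction problem.

Let $D=\{1,\dots,d\}$ be a domain and $K$ a field. A *language* $\mathcal F$ is a finite set of functions $f:D^r\to K$ of arbitrary arities. An instance $I$ of #CSP($\mathcal F$) has variables $x_1,\dots,x_n$ and a list of constraints $(f,i_1,\dots,i_r)$. The task is to compute

$$Z(I)=\sum_{\mathbf x\in D^n}F_I(\mathbf x),\qquad F_I(\mathbf x)=\prod_{(f,i_1,\dots,i_r)\in I}f(x_{i_1},\dots,x_{i_r}).$$

We take the weights to be algebraic over the prime field, so $K$ is a number field or a finite field. Three lines of work are closest to ours.

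> **Exact counting**: Bulatov [2] proved the dichotomy for unweighted languages, and Dyer and Richerby [11] gave a second proof. Cai, Chen and Lu [9] treated nonnegative weights. Cai and Chen [7] treated all algebraic complex weights, using three conditions called Block Orthogonality, Type Partition and Mal'tsev. A recent preprint of Zhou [22] extends the dichotomy to Holant problems, still in characteristic zero.
>
> **Recognizing the tractable languages**: For unweighted and nonnegative languages this is in NP [11, 9]. Cai and Chen asked whether their criterion is decidable, and whether it is in NP. Liu and Meng [19] proved that it is decidable, without a bound on the running time, and that Block Orthogonality implies the other two conditions. Zhou [22] gives efficient tests when the domain size is fixed.
>
> **Modular counting**: Dichotomies are known for the Boolean domain, by Faben [12] and by Guo, Huang, Lu and Xia [16], and for unweighted graph homomorphisms, by Bulatov and Kazeminia [5]. The last two authors have partial results for general unweighted languages [17], and they study three-element and conservative ones in [6]. To our knowledge, no dichotomy for all languages on a domain of size $d\ge4$ was known modulo any prime.

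A language is *conservative* if it contains the indicator function of every subset of $D$. Our main result is the following.

**Theorem 1** (main). *Let $\mathcal F$ be a language on a $d$-element domain with values in $K$. Suppose that*

1. *$K$ is a number field; or*
2. *$K$ is a finite field of characteristic $p\ge d$; or*
3. *$K$ is a finite field of any characteristic $p$, and $\mathcal F$ is conservative.*

*Then #CSP($\mathcal F$) is either in polynomial time or hard, where hard means #P-hard in case 1 and $\#_p$P-hard in cases 2 and 3. The criterion is decidable.*

Case 1 is the theorem of Cai and Chen, with decidability due to [19]. Cases 2 and 3 are new. Apart from a trivial exception when $p=d$, the criterion is the same in all three cases. We call it the *Torsion condition* (Section 3). One consequence relates exact counting to modular counting.

**Corollary 1.** *If an integer-valued language is on the hard side of the dichotomy over $\mathbb Q$, then it is $\#_p$P-hard modulo all but finitely many primes $p$.*

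Exceptional primes larger than $d$ do occur, as we show in Section 6.3.

For a complex function $f$ on $D$, define a function of the same arity on the domain $D^8$ by

$$f^*(z_1,\dots,z_r)=\prod_{i=1}^4 f(z_{1,i},\dots,z_{r,i})\prod_{i=5}^8\overline{f(z_{1,i},\dots,z_{r,i})}.$$

Write $[a,b,c,c']$ for the element $(a,b,c,c',a,b,c,c')$ of $D^8$.

**Theorem 2.** *For a language $\mathcal F$ with algebraic complex weights, the following are equivalent.*

(a) *$\mathcal F$ satisfies the three conditions of Cai and Chen.*

(b) *$\mathcal F$ satisfies the Torsion condition.*

(c) *Some permutation $\pi$ of $D^8$ preserves $f^*$ for every $f\in\mathcal F$ and satisfies*

$$\pi[a,a,a,b]=[a,a,a,b],\qquad \pi[a,a,b,b]=[a,b,b,a]\qquad\text{for all }a,b\in D.$$

*With both $D$ and $\mathcal F$ as input, deciding these statements is in NP and reduces in polynomial time to graph isomorphism.*

By Babai's algorithm [1], the decision takes quasipolynomial time.

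One would like Theorem 1 with no restriction on the characteristic. We do not prove this. Section 8 shows that the Torsion condition is not the right criterion in general when $p<d$.

**Proof Sketch**

We close $\mathcal F$ under products, summation, pinning and multiplicative changes of the weights. If some function in the closure has a $2\times2$ submatrix with exactly one zero, a minimal example gives a direct reduction from #3SAT. Otherwise all supports share a Mal'tsev polymorphism, and we sum out one variable at a time, following Cai and Chen. For this algorithm to work, the polymorphism must also preserve the relation "these two rows are proportional."

Over $\mathbb C$ this follows from the orthogonality of non-proportional rows, which is proved with absolute values. Over a finite field there are no absolute values, and orthogonality can fail for tractable languages. We show instead that no function in the closure has a multiplicative interaction among three independent arguments. Such an interaction would produce interactions among arbitrarily many arguments. The Graham–Rothschild theorem extracts a weighted AND gate from these, and the gate produces the forbidden submatrix. It follows that certain sums are quadratic functions on a finite abelian group. A Gauss sum then shows that the relevant matrices come from character tables, which gives the required relation.

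For Theorem 2, we replace the Torsion condition by one identity of degree eight, whose degree depends on neither the domain nor the field.

# 2 Preliminaries

## 2.1 Notation

Throughout, $K$ is a number field contained in $\mathbb C$, or a field with $q$ elements and characteristic $p$. We identify relations with their indicator functions. Inverses of functions are taken entrywise, with $0^{-1}=0$. For a unary function $\mu$ and $B\subseteq D$, put $\mu(B)=\sum_{y\in B}\mu(y)$.

A function $G$ of arity $n\ge2$ defines a $d^{n-1}\times d$ matrix $\mathbf M_G$, whose columns are indexed by the last variable. A matrix is *rectangular* if no $2\times 2$ submatrix has exactly one zero. Equivalently, any two rows have equal or disjoint supports. We call $G$ rectangular if $\mathbf M_G$ is. The *cross ratio* of a matrix $\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)$ with nonzero entries is $\alpha\delta/(\beta\gamma)$.

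## 2.2 Counting CSP over a Field

We call #CSP($\mathcal F$) *hard* if #3SAT, with its answer read in $K$, has a polynomial-time Turing reduction to it. This gives the two kinds of hardness in Theorem 1.

For an $n$-ary function $F$ and $1\le t\le n$, let $F^{[t]}$ be the sum of $F$ over its last $n-t$ variables. As in [7], $\mathcal W_{\mathcal F}$ is the set of all functions $F_I^{[t]}$, and we call its members *gadget functions*. Let $\mathrm{Aut}(\mathcal F)$ be the group of permutations of $D$ preserving every function in $\mathcal F$. It preserves every gadget function as well.

**Definition 1.** *A language $\mathcal F$ is* nondegenerate *if, for all pairwise disjoint nonempty sets $B_1,\dots,B_k\subseteq D$, some unary $\mu\in\mathcal W_{\mathcal F}$ has $\mu(B_i)\ne0$ for every $i$.*

If the characteristic is zero or exceeds $d$, then $\mu=1$ shows that every language is nondegenerate. A conservative language is also nondegenerate: let $\mu$ select one element from each $B_i$.

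If $\mathcal F$ is nondegenerate, then $|\mathrm{Aut}(\mathcal F)|\neq0$ in $K$. Otherwise some automorphism has a cycle of length $p$, and every unary gadget function sums to zero over that cycle.

## 2.3 Expressible Functions

Let $\mathrm{EQ}$ be the binary equality relation, and let $\delta_a$ be the indicator of $\{a\}$. Given a function $G$, let $\Gamma$ be the multiplicative monoid generated by its nonzero values. If $\tau:\Gamma\to(K,\cdot)$ is a monoid homomorphism, extended by $\tau(0)=0$, we call $\tau\circ G$ a *twist* of $G$.

The inverse and the support of $G$ are twists. So is $\overline G$, when $K\subset \mathbb C$ is closed under conjugation. If the nonzero values of $G$ are powers $\lambda^j$, $j\geq 0$, of a rational $\lambda>1$, then the relation $\{\mathbf x:G(\mathbf x)=1\}$ is also a twist.

**Definition 2.** *Let $\langle\mathcal F\rangle$ be the smallest set that contains $\mathcal F$, $\mathrm{EQ}$, all $\delta_a$ and all constant functions, and is closed under forming gadget functions and twists. Its members are called* expressible.

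In particular, we may multiply and divide expressible functions, and permute, identify, pin or sum out their variables. The next two lemmas adapt standard arguments: pinning through automorphisms [20, 4, 13], and the interpolation behind the Purification Lemma of [7].

**Lemma 1.** *Let $\mathcal H$ be a language on a finite domain $E$, with $\mathrm{EQ}\in\mathcal H$. The indicator of $\mathrm{Aut}(\mathcal H)$, as a function of $(z_a)_{a\in E}\in E^E$, is a linear combination of functions defined by instances of #CSP($\mathcal H$).*

*Proof.* Expand the product

$$\prod_{a\ne b}\bigl(1-\mathrm{EQ}(z_a,z_b)\bigr)\ \prod_{f,\mathbf a,c}\frac{f(z_{a_1},\dots,z_{a_r})-c}{f(\mathbf a)-c},$$

where $f\in\mathcal H$ has arity $r$, $\mathbf a\in E^r$, and $c$ runs over the values of $f$ other than $f(\mathbf a)$. $\square$

**Lemma 2.** *If $|\mathrm{Aut}(\mathcal F)|\ne0$ in $K$, then $\#\mathsf{CSP}(\mathcal G)\le_T\#\mathsf{CSP}(\mathcal F)$ for every finite $\mathcal G\subset\langle\mathcal F\rangle$.*

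*Proof.* We enlarge $\mathcal F$ in steps. First add $\mathrm{EQ}$, which is simulated by merging variables.

Next add all the $\delta_a$. Given an instance $I$ using them, replace each $\delta_a(x)$ by $\mathrm{EQ}(x,z_a)$, with $d$ new variables $z_a$. Summing out the old variables gives a gadget function $G(\mathbf z)$, which equals $Z(I)$ whenever $\mathbf z$ is an automorphism. By Lemma 1, a constant number of queries gives $|\mathrm{Aut}(\mathcal F)|\cdot Z(I)$.

Constant functions only rescale the answer, and gadget functions are simulated by substitution. It remains to treat a twist. Suppose $I$ uses $\tau\circ G$ in $s$ constraints, and obtain $I_j$ by replacing each of them with $j$ copies of $G$. Let $C$ be the set of nonzero products of $s$ values of $G$. It has polynomial size. Grouping assignments by this product gives coefficients $N_c\in K$ with

$$Z(I_j)=\sum_{c\in C}N_c\,c^j\quad(j\ge1),\qquad Z(I)=\sum_{c\in C}N_c\,\tau(c).\tag{1}$$

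The equations for $j=1,\dots,|C|$ form a Vandermonde system, which determines the $N_c$. $\square$

## 2.4 Averaging and Localization

In this subsection $\mathcal F$ is nondegenerate.

**Lemma 3** (Averaging). *Let $X$ be an expressible rectangular relation, and let $X'$ be its projection omitting the last coordinate. Let $G$ be expressible. Suppose $G'(\mathbf x,\mathbf y)$ vanishes for $\mathbf x\notin X'$ and equals $G(\mathbf x,z,\mathbf y)$ whenever $(\mathbf x,z)\in X$. Then $G'$ is expressible. In particular, $X'$ is expressible.*

*Proof.* The distinct nonempty row supports of $X$ are disjoint. Choose $\mu$ with nonzero sum on each. Then

$$G'(\mathbf x,\mathbf y)=\Bigl(\sum_z\mu(z)X(\mathbf x,z)\Bigr)^{-1}\sum_z\mu(z)X(\mathbf x,z)G(\mathbf x,z,\mathbf y).\qquad\square$$

**Lemma 4** (Localization). *Suppose all expressible relations of arity between $2$ and $n$ are rectangular. Let $X\subseteq D^n$ and $G(\mathbf x,\mathbf y)$ be expressible, and suppose the functions $G(\mathbf x,*)$, $\mathbf x\in X$, are not all equal. Then there are an expressible $A\subseteq D$ and an expressible $G'(z,\mathbf y)$, vanishing for $z\notin A$, such that the functions $G'(z,*)$, $z\in A$, are among these functions and are not all equal.*

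*Proof.* Choose a longest prefix such that $G(\mathbf x,*)$ is not the same for all $\mathbf x\in X$ extending it. Let $\ell<n$ be its length, and pin $x_1,\dots,x_\ell$ to it. On the remaining tuples of $X$, the function $G(\mathbf x,*)$ depends only on $x_{\ell+1}$. Remove $x_n,\dots,x_{\ell+2}$ by Lemma 3. $\square$

## 2.5 Mal'tsev Polymorphisms and Witness Functions

A *Mal'tsev operation* is a map $m:D^3\to D$ with $m(a,b,b)=m(b,b,a)=a$. It is a *polymorphism* of $\Phi\subseteq D^n$ if $\Phi$ is closed under coordinatewise application of $m$. Such a relation gives a rectangular matrix for every division of its variables into row variables and column variables.

Write $a\sim_i b$ if two tuples of $\Phi$ agree before position $i$ and have $a$ and $b$ in position $i$. A *witness function* chooses, for each value $a$ occurring in position $i$, a tuple $\omega(i,a)\in\Phi$ with that value there. The tuples $\omega(i,a)$ and $\omega(i,b)$ must agree before position $i$ whenever $a\sim_i b$. The following known facts involve no weights.

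**Lemma 5** ([3, 11]; see [7, Section 2.8 and Lemma 26]). *Fix a Mal'tsev operation $m$, and let $\Phi\subseteq D^n$ be closed under $m$.*

1. *Each $\sim_i$ is an equivalence relation. For $\mathbf x\in\Phi$, the prefix $(x_1,\dots,x_{i-1},b)$ extends to a tuple of $\Phi$ exactly when $b\sim_i x_i$.*
2. *The tuples of a witness function generate $\Phi$ under $m$.*
3. *Given a witness function, one can in polynomial time test membership in $\Phi$, and compute a witness function after fixing any set of coordinates.*
4. *For a fixed finite set of relations closed under $m$, a witness function for the solution set of an instance can be computed in polynomial time.*

A *search* in $\Phi$ takes a partial assignment and returns a tuple of $\Phi$ extending it, or reports that none exists.

**Lemma 6.** *If $\Phi$ is closed under $m$, then a witness function for $\Phi$ can be computed with $O(d^2n)$ searches.*

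*Proof.* For each $i$ and each $a$ not yet treated, search for $\mathbf x\in\Phi$ with $x_i=a$. If one exists, search for an extension of $(x_1,\dots,x_{i-1},b)$ for every $b$. By Lemma 5(1), this gives witnesses with a common prefix for the whole class of $a$. $\square$

# 3 A Complexity Dichotomy for #CSP over a Field

We use two conditions on $\mathcal F$. Both concern functions of arity at least two.

> **Torsion**: For every $G\in\mathcal W_{\mathcal F}$, the matrix $\mathbf M_G$ is rectangular and all its cross ratios are roots of unity.
>
> **Rectangularity**: Every $G\in\langle\mathcal F\rangle$ is rectangular.

The following lemma is proved in Section 5.

**Lemma 7.** *For every language, the Torsion and Rectangularity conditions are equivalent.*

## 3.1 Hardness Part of the Dichotomy

We prove the next lemma in Section 4.

**Lemma 8.** *If $\mathcal F$ is nondegenerate and violates the Rectangularity condition, then #CSP($\mathcal F$) is hard.*

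## 3.2 Algorithmic Part of the Dichotomy

Assume that $\mathcal F$ is nondegenerate and satisfies the Rectangularity condition. The algorithm rests on two structural lemmas, proved in Sections 5 and 6.

**Lemma 9.** *All expressible relations share a Mal'tsev polymorphism $m$.*

**Lemma 10.** *Let $G$ be expressible of arity at least two, and let $b\in D$. On $X_b=\{\mathbf x:G(\mathbf x,b)\ne0\}$, define the scaled row $h_b(\mathbf x)=G(\mathbf x,*)/G(\mathbf x,b)$. Then $h_b$ takes at most $d$ values, and the relation $\{(\mathbf x,\mathbf x')\in X_b^2:h_b(\mathbf x)=h_b(\mathbf x')\}$ is expressible.*

The elimination scheme below is that of Cai and Chen. Lemma 10 allows a short implementation of their splitting step.

**Lemma 11.** *Under these assumptions, #CSP($\mathcal F$) is in polynomial time.*

*Proof.* Let $F=F_I$, and let $\Phi_t$ be the support of $F^{[t]}$. By Lemma 9, each $\Phi_t$ is closed under $m$. For $t=n,\dots,1$ we construct a witness function of $\Phi_t$ and a procedure evaluating $F^{[t]}$. For $t=n$, these come from Lemma 5(4) and from the instance itself.

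Suppose both are available for some $t\ge2$, and apply Lemma 10 to $G=F^{[t]}$. Since $m$ preserves the relation in that lemma, $h_b(m(\mathbf x,\mathbf x',\mathbf x''))$ is determined by $h_b(\mathbf x)$, $h_b(\mathbf x')$ and $h_b(\mathbf x'')$.

Given $b$ and a partial assignment, compute a witness function for the set $X'$ of tuples in $X_b$ extending the assignment. Evaluate $h_b$ on the witnesses, and keep one tuple for each value. Then apply $m$ to triples of kept tuples, keeping any result with a new value, until no new value appears. At most $d$ tuples are kept. Because the witnesses generate $X'$, we obtain every value of $h_b$ on $X'$, each with a representative.

We can therefore list the values $\mathbf v$ of $h_b$ and perform searches in each class $h_b^{-1}(\mathbf v)$. Each class is expressible, by pinning, and hence closed under $m$. Compute and store its witness function using Lemma 6. For $\mathbf x\in h_b^{-1}(\mathbf v)$ we have

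$$F^{[t-1]}(\mathbf x)=F^{[t]}(\mathbf x,b)\sum_{y\in D}v_y,\tag{2}$$

and $F^{[t-1]}(\mathbf x)=0$ if $\mathbf x$ lies in no class for any $b$. So $\Phi_{t-1}$ is the union of the classes with $\sum_yv_y\neq0$. We can search in this union, and Lemma 6 gives its witness function.

By (2), evaluating $F^{[t-1]}$ takes at most $d^2$ membership tests with stored witness functions and one evaluation of $F^{[t]}$. Every evaluation therefore takes polynomial time. All numbers involved have polynomial size, since each is obtained from values of the $F^{[t]}$ by a constant number of field operations. Finally, $Z(I)=\sum_bF^{[1]}(b)$. $\square$

## 3.3 Proof of Theorem 1

By Lemmas 7, 8 and 11, a nondegenerate language is tractable if it satisfies the Torsion condition, and hard otherwise. This covers every case of Theorem 1 except $p=d$.

Let $p=d$. If $\mathcal F$ has an automorphism of order $p$, it divides $D^n$ into orbits of size $p$ on which $F_I$ is constant. Then $Z(I)=0$ for all $n\geq1$.

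Otherwise Lemma 2 lets us add all the $\delta_a$, which does not change $\langle\mathcal F\rangle$. The new language is nondegenerate: use $\delta_1$ for the family $\{D\}$, and use $\mu=1$ for every other family, whose sets have fewer than $p$ elements. So the Torsion condition is again the criterion. Its decidability is proved in Section 7. $\square$

# 4 The Rectangularity Condition

We prove Lemma 8. Throughout this section $\mathcal F$ is nondegenerate.

Let $A\subseteq D$ be expressible, $\emptyset\ne S\subsetneq A$ and $\lambda\in K\setminus\{1\}$. The *gate* $T_k$ is the $k$-ary function equal to $\lambda$ on $S^k$, to $1$ on $A^k\setminus S^k$, and to $0$ elsewhere. Let $\sigma:A\to\{0,1\}$ be the indicator of $S$, applied to tuples coordinatewise. Put $k_0=pq+4$ if $K$ is finite, and $k_0=3$ otherwise.

**Lemma 12.** *Suppose $T_{k_0}$ is expressible. If $K$ is a number field, suppose also that $\lambda$ is a rational greater than $1$. Then the relations*

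$$\mathrm{NEQ}=\{(x,y)\in A^2:\sigma(x)\neq\sigma(y)\},\qquad \mathrm{NAND}=A^3\setminus S^3$$

*are expressible.*

*Proof.* Identifying variables gives $T_k$ for all $k\le k_0$. Choose $\mu$ such that $\alpha=\mu(A\setminus S)$ and $\beta=\mu(S)$ are nonzero.

First let $\lambda=0$, so that $T_3=\mathrm{NAND}$. If $\alpha+\beta=0$, then

$$T_2(x,y)\sum_z\mu(z)T_2(z,x)T_2(z,y)=\alpha\cdot\mathrm{NEQ}(x,y),$$

and we are done. Otherwise $(\alpha+\beta)^{-1}\sum_z\mu(z)T_{k_0}(z,\mathbf x)$ is a gate of arity $pq+3$ with parameter $\alpha/(\alpha+\beta)\notin\{0,1\}$.

We may thus assume that $\lambda\ne0$, and that $T_k$ is expressible for $k\le pq+3$ (for $k\le3$ in a number field). Every $g:\{0,1\}^k\to\mathbb Z$ is an integer combination of monomials. Multiplying gates, their inverses and a constant therefore expresses $\lambda^{g(\sigma(\mathbf x))}$ on $A^k$.

Let $\rho$ be any Boolean relation of arity at most three. It suffices to express $\rho(\sigma(\mathbf x))$. In a number field, this is a twist of $\lambda^{1-\rho(\sigma(\mathbf x))}$.

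In a finite field, let $r\ge2$ be the order of $\lambda$, so that $r<q$ and $\gcd(r,p)=1$. Put $n=pq$, and give $\varepsilon\in\{0,1\}^n$ the weight $w(\varepsilon)=\alpha^{n-|\varepsilon|}\beta^{|\varepsilon|}$. Each value of $w$ is attained at least $n$ times. This is clear for $0<|\varepsilon|<n$, and the two extreme points have the same weights as the points with $|\varepsilon|=q-1$ and $|\varepsilon|=n-q+1$, respectively.

Since $n\ge pr$, each level set of $w$ can be divided into groups of size $p$ and groups of size $r$. Let $g_0$ be $0$ on the groups of size $p$, and let it take the values $0,\dots,r-1$ on each group of size $r$. Then $\sum_\varepsilon w(\varepsilon)\lambda^{g_0(\varepsilon)}=0$. Obtain $g_1$ by increasing $g_0$ by one at a single point. The corresponding sum for $g_1$ is nonzero. Hence

$$\sum_{\mathbf z\in A^n}\mu(z_1)\cdots\mu(z_n)\,\lambda^{g_{\rho(\sigma(\mathbf x))}(\sigma(\mathbf z))}$$

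is expressible and is a nonzero multiple of $\rho(\sigma(\mathbf x))$. $\square$

*Proof of Lemma 8.* Choose a non-rectangular expressible relation $R$ of least arity, and among those, one of least cardinality. Write $R_{\mathbf x}$ for the support of row $\mathbf x$. There are rows $\mathbf a,\mathbf b$ and columns $c,c'$ with $c,c'\in R_{\mathbf a}$, $c\in R_{\mathbf b}$ and $c'\notin R_{\mathbf b}$. Let $X=\{\mathbf x:c\in R_{\mathbf x}\}$ and $B=R_{\mathbf a}$. The relation $R\cap(X\times B)$ is expressible and not rectangular, so it equals $R$.

Let $\mathbf x\in X$ with $R_{\mathbf x}\ne B$. Then $R\cap(X\times R_{\mathbf x})$ is smaller than $R$, so it is rectangular. Its rows over $X$ all contain $c$, and hence they all equal $R_{\mathbf x}$. Thus $R_{\mathbf x}\subseteq R_{\mathbf x'}$ for all $\mathbf x'\in X$. It follows that exactly two supports occur over $X$, namely $B$ and a nonempty set $B_1\subsetneq B$.

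By the minimality of the arity, Lemma 4 applies. It gives an expressible binary relation $R'\subseteq A\times B$ whose row supports are $B$ on a nonempty set $S\subsetneq A$ and $B_1$ on $A\setminus S$. Choose $\nu$ with nonzero sums on $B_1$ and $B\setminus B_1$, taking $\nu=1$ in a number field. Then

$$\nu(B_1)^{-1}\sum_y\nu(y)\prod_{i=1}^{k_0}R'(x_i,y)$$

is a gate with $\lambda=\nu(B)/\nu(B_1)\ne1$. By Lemma 12, NEQ and NAND are expressible. Let $\mu,\alpha,\beta$ be as in its proof.

Given a 3-CNF formula with $n$ variables, create one variable for each of its $2n$ literals, and apply $\mu$ to each. Apply NEQ to complementary literals and NAND to each clause. Values in $S$ stand for false literals. The partition function is $(\alpha\beta)^n$ times the number of satisfying assignments, and Lemma 2 completes the reduction. $\square$

# 5 The Mal'tsev Polymorphism and the Torsion Condition

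## 5.1 Proof of Lemma 9

We use the local-to-global argument of Freese and Valeriote [14]. Let $P$ be the set of ternary operations preserving every expressible relation. It contains the projections and is closed under composition. Its members satisfy $t(a,a,a)=a$, because they preserve $\delta_a$.

Viewed as a relation of arity $d^3$, the set $P$ is expressible. Indeed, finitely many relations exclude all operations outside $P$, and preserving a relation is a conjunction of constraints. By Lemma 3, the binary relation

$$\{(t(a,b,b),\,t(c,c,c')):t\in P\}$$

is expressible for all $a,b,c,c'$. It contains $(a,c)$, $(b,c)$ and $(b,c')$, so it contains $(a,c')$.

For nonempty $S,T\subseteq D^2$, say that $t\in P$ *fits* $(S,T)$ if $t(a,b,b)=a$ for all $(a,b)\in S$ and $t(c,c,c')=c'$ for all $(c,c')\in T$. We have found such a $t$ when $|S|=|T|=1$. We proceed by induction on $|S|+|T|$.

If $|S|\ge2$, pick $(a,b)\in S$. Let $t_1$ fit $(S\setminus\{(a,b)\},T)$, and let $t_2$ fit $(\{(a,t_1(a,b,b))\},T)$. Direct substitution shows that

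$$t_2\bigl(x,\ t_1(x,y,y),\ t_1(x,y,z)\bigr)$$

fits $(S,T)$. The case $|T|\ge2$ is symmetric, by reversing the order of the arguments. An operation fitting $(D^2,D^2)$ is the required $m$. $\square$

## 5.2 Normalized Blocks

Assume that $\mathcal F$ is nondegenerate and satisfies the Rectangularity condition. Let $G(\mathbf x,\mathbf y)$ be expressible, with $G(\mathbf x_0,\mathbf y_0)\neq0$. By Lemma 9, the expressible function

$$M(\mathbf x,\mathbf y)=\frac{G(\mathbf x,\mathbf y)\,G(\mathbf x_0,\mathbf y_0)}{G(\mathbf x,\mathbf y_0)\,G(\mathbf x_0,\mathbf y)}\tag{3}$$

has support $X\times Y$, where $X$ and $Y$ are the supports of column $\mathbf y_0$ and row $\mathbf x_0$. We view $M$ as a matrix on $X\times Y$ and call it a *normalized block*. Its row $\mathbf x_0$ and column $\mathbf y_0$ consist of ones, and its other entries are cross ratios of $G$.

Taking $\mathbf y_0=b$, we see that Lemma 10 amounts to the following statement.

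> $(\ast)$ A normalized block on $X\times B$, with $B\subseteq D$, has at most $d$ distinct rows, and equality of its rows is an expressible relation on $X$.

**Lemma 13.** *Under the assumptions of this subsection, every entry of a normalized block is a root of unity.*

*Proof.* This is trivial in a finite field, so let $K$ be a number field. Suppose some entry of $M$ is not a root of unity. The group generated by the entries is finitely generated, so it has a homomorphism $\nu$ to $\mathbb Z$ that is nonzero on this entry. Put $g=\nu\circ M$. The function $2^g$ on $X\times Y$ is a twist of $M$.

The points $g(\mathbf x,*)\in\mathbb Z^Y$ are not all equal. Choose an edge of their convex hull, and an integer linear form $\ell$ that attains its minimum $\ell_0$ on the hull exactly along this edge. The function $2^{\ell(g(\mathbf x,*))-\ell_0}$ on $X$ is expressible, using pinned columns and their inverses. A twist of it gives the set $X'$ of those $\mathbf x$ whose points lie on the edge.

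Let $\mathbf x_1$ correspond to an endpoint. On $X'\times Y$ we have

$$g(\mathbf x,\mathbf y)-g(\mathbf x_1,\mathbf y)=s(\mathbf x)\,t(\mathbf y),$$

where $s\ge0$, $s(\mathbf x_1)=t(\mathbf y_0)=0$, and neither $s$ nor $t$ is constant. Let $\mathbf y_1$ minimize $t$. Normalizing $2^g$ at $(\mathbf x_1,\mathbf y_1)$ expresses $2^{s(\mathbf x)(t(\mathbf y)-t(\mathbf y_1))}$ on $X'\times Y$, with nonnegative integer exponents. A further twist expresses the relation "$s(\mathbf x)=0$ or $t(\mathbf y)=t(\mathbf y_1)$" on $X'\times Y$. Its matrix is not rectangular, contradicting Lemma 9. $\square$

*Proof of Lemma 10 for number fields.* Let $\mu$ be any expressible unary function that is positive on $B$, and put

$$H(\mathbf x,\mathbf x')=\sum_{y\in B}\mu(y)\,M(\mathbf x,y)/M(\mathbf x',y).\tag{4}$$

By Lemma 13, $H$ is Hermitian on $X\times X$, with diagonal entries $\mu(B)$. If $H(\mathbf x,\mathbf x')\ne0$, the same lemma shows that the cross ratio $\mu(B)^2/|H(\mathbf x,\mathbf x')|^2$ is a root of unity, so it equals $1$. Equality in the triangle inequality then makes rows $\mathbf x$ and $\mathbf x'$ of $M$ proportional, and hence equal.

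So (4) vanishes for distinct rows. With $\mu=1$, the support of $H$ is the row equality relation, and distinct rows are orthogonal. This proves $(\ast)$. $\square$

## 5.3 Proof of Lemma 7

In a finite field, Rectangularity implies Torsion trivially. In a number field it does so by Lemma 13, since every language is then nondegenerate.

For the converse, let $e$ be the number of roots of unity in $K$. The Torsion condition says that

$$\alpha\beta\gamma\bigl((\alpha\delta)^e-(\beta\gamma)^e\bigr)=0\tag{5}$$

for every $2\times2$ submatrix $\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)$ of every gadget function, with rows and columns in any order. We check that this property survives each step in the proof of Lemma 2.

Consider a gadget using EQ, and merge the variables that EQ joins. If the column variable merges with a row variable, each row has at most one nonzero entry. Otherwise every nonzero row is a row of the merged gadget. In both cases (5) holds. For a gadget using the $\delta_a$, replace $\delta_a(x)$ by $\mathrm{EQ}(x,z_a)$ with new row variables $z_a$. The old matrix is a submatrix of the new one. Adding constant functions or gadget functions clearly preserves (5).

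Finally, consider a gadget using a twist $\tau\circ G$. Its entries have expansions as in (1). Since $\tau$ is multiplicative, the left side of (5) is a finite sum $\sum_{c\ne0}N'_c\,\tau(c)$, and it becomes $\sum_{c\ne0}N'_c\,c^j$ when $\tau\circ G$ is replaced by $G^j$. The latter sum vanishes for all $j\ge1$, so every $N'_c$ is zero.

Thus every expressible function satisfies (5), and so is rectangular. $\square$

# 6 Row Classes over Finite Fields

We prove $(\ast)$, and hence Lemma 10, when $K$ is finite. We continue to assume that $\mathcal F$ is nondegenerate and satisfies the Rectangularity condition.

## 6.1 The Row Group

Let $M$ be a normalized block on $X\times B$, with $B\subseteq D$. Its rows $u_{\mathbf x}=M(\mathbf x,*)$ generate a subgroup $U$ of $(K^\times)^B$, the *row group*. Each element of $U$ is an expressible unary function.

The exponent of $U$ divides $q-1$. Hence $|U|\ne0$ in $K$, there are exactly $|U|$ characters $U\to K^\times$, and Fourier inversion holds. Each $y\in B$ defines a character $\chi_y(u)=u(y)$. Two columns define the same character exactly when they are equal.

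Put $L=|U|$. For $\xi=(\mathbf x_1,\dots,\mathbf x_L)\in X^L$, write $u_\xi=u_{\mathbf x_1}\cdots u_{\mathbf x_L}$. Since one row is the identity, every element of $U$ has this form. The function $(\xi,y)\mapsto u_\xi(y)$ is expressible.

For an expressible unary $\mu$, define $\phi_\mu:U\to K$ by

$$\phi_\mu(u)=\sum_{y\in B}\mu(y)u(y)=\sum_\chi w_\mu(\chi)\chi(u),\qquad w_\mu(\chi)=\mu(\{y\in B:\chi_y=\chi\}).$$

Let $U_\mu$ be the support of $\phi_\mu$. Call $\mu$ *good* if $\phi_\mu(1)\ne0$ and $w_\mu(\chi_y)\ne0$ for all $y\in B$.

**Lemma 14.** *A good $\mu$ exists. Whenever $\phi_\mu(1)\ne0$, the set $U_\mu$ is a subgroup of $U$.*

*Proof.* By nondegeneracy, some $\mu$ has $w_\mu(\chi_y)\ne0$ for all $y$. Characters are linearly independent, so $\phi_\mu(u)\ne0$ for some $u$. Then $\mu u$ is good.

The expressible matrix $\phi_\mu(u_\xi u_{\xi'})$ is rectangular by Lemma 9. So if $1,u,u'\in U_\mu$, then $uu'\in U_\mu$. $\square$

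## 6.2 Interactions

Let $X_1,\dots,X_k$ be expressible relations with base points $o_i\in X_i$. An *interaction of order $k$* is an expressible function with support $X_1\times\dots\times X_k$ that equals $1$ there whenever some argument is its base point, but is not identically $1$ there. It is *simple* if every $X_i$ is unary.

We need the following form of the Graham–Rothschild theorem [15].

> For all $j\le k$ and $c$, the following holds when $N$ is large enough. If the partitions of $\{1,\dots,N\}$ into $j$ parts are colored with $c$ colors, then some partition into $k$ parts has all its coarsenings into $j$ parts of one color.

**Lemma 15.** *There is no interaction of order three.*

*Proof.* Suppose there is one. We derive a contradiction in three steps.

*Step 1: a simple interaction.* Apply Lemma 4 to the first argument, obtaining $G'(z,*)$ for $z\in A$. Choose $o\in A$ and divide by $G'(o,*)$. The result is an interaction with $X_1=A$. Do the same for the other two arguments.

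*Step 2: unbounded order.* Let $G$ be a simple interaction of order $k\ge3$. View it as a normalized block with $X=X_1\times\dots\times X_{k-1}$ and $B=X_k$. Let $\mu$ be good, and write $\phi=\phi_\mu$.

The relation $\{\mathbf x\in X:u_{\mathbf x}\in U_\mu\}$ is expressible. For each $\mathbf x\in X$, it contains

$$(x_1,o_2,\dots,o_{k-1}),\qquad(o_1,o_2,\dots,o_{k-1}),\qquad(o_1,x_2,\dots,x_{k-1}),$$

because the corresponding rows consist of ones. Applying $m$ shows that it contains $\mathbf x$. By Lemma 14, $U_\mu=U$, so $\phi$ has no zeros.

As $G$ has two distinct columns, $\phi$ has at least two nonzero Fourier coefficients. Thus $\phi/\phi(1)$ is not a character. Consequently, for some $v\in U$, the function

$$G_v(\mathbf x,\mathbf x')=\frac{\phi(v\,u_{\mathbf x}u_{\mathbf x'})\,\phi(v)}{\phi(v\,u_{\mathbf x})\,\phi(v\,u_{\mathbf x'})}$$

is not identically $1$ on $X\times X$. Indeed, otherwise $\phi(vu_{\mathbf x})/\phi(v)$ would be unchanged when $v$ is multiplied by a generator. It would then be independent of $v$, and $\phi/\phi(1)$ would be multiplicative.

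This $G_v$ is a simple interaction of order $2k-2>k$. So there are simple interactions of arbitrarily large order.

*Step 3: a gate.* Take one of very large order, and a point $\mathbf a$ of its support where it is not $1$. For any prescribed $N$, we may assume that $N$ coordinates have the same triple $(X_i,o_i,a_i)=(A,o,a)$. Pin the other coordinates according to $\mathbf a$. We get an interaction $G$ on $A^N$ with $G(a,\dots,a)\ne1$.

For $j\le d$, color each partition of $\{1,\dots,N\}$ into $j$ parts by the function $A^j\to K$ obtained from $G$ by identifying the variables in each part. Here the parts are ordered by their least elements. The number of colors does not depend on $N$. Apply the Graham–Rothschild theorem successively for $j=1,\dots,d$. For large $N$, we obtain a partition into $k_0+d$ parts whose coarsenings into $j$ parts have one color for each $j\le d$.

Identifying variables along this partition gives an expressible $G'$ on $A^{k_0+d}$. By construction, $G'(\mathbf x)$ depends only on the list of distinct entries of $\mathbf x$ in order of first appearance. Its value is not $1$ on the list $(a)$, and is $1$ on every list containing $o$.

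Choose a longest list whose value $\lambda$ is not $1$, and let $S$ be its set of entries. Then $\emptyset\ne S\subsetneq A$. Pin the first $d$ variables so that they produce this list. The remaining function equals $\lambda$ on $S^{k_0}$. It equals $1$ elsewhere on $A^{k_0}$, since any entry outside $S$ lengthens the list. So it is a gate. By Lemma 12, NAND is expressible, contradicting Rectangularity. $\square$

## 6.3 Character Tables

The next lemma is a finite-field counterpart of the group condition for complex graph homomorphisms [8].

**Lemma 16.** *Every character of $U$ equals $\chi_y$ for some $y\in B$. Hence $M$ has exactly $|U|$ distinct columns, and $|U|\le d$.*

*Proof.* Let $\mu$ be good, and write $\phi=\phi_\mu$. For $u,v\in U_\mu$, put

$$\beta(u,v)=\frac{\phi(uv)\,\phi(1)}{\phi(u)\,\phi(v)}.$$

The relation $X_0=\{\xi\in X^L:u_\xi\in U_\mu\}$ is expressible. Give it a base point with $u_\xi=1$. The function

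$$\frac{\beta(u_\xi u_{\xi'},u_{\xi''})}{\beta(u_\xi,u_{\xi''})\,\beta(u_{\xi'},u_{\xi''})}$$

on $X_0^3$ is expressible and equals $1$ when any argument is the base point. By Lemma 15 it is identically $1$. So the symmetric function $\beta$ is multiplicative in each argument.

Suppose $v\in U_\mu$ satisfies $\beta(v,u)=1$ for all $u\in U_\mu$. Then $\phi(vu)=\phi(u)\phi(v)/\phi(1)$ for all $u\in U$, since both sides vanish outside $U_\mu$. Comparing Fourier coefficients gives $v(y)=\phi(v)/\phi(1)$ for every $y\in B$. As $M$ has a column of ones, $v=1$. Hence $\sum_{u\in U_\mu}\beta(v,u)=0$ for every $v\ne1$ in $U_\mu$.

Now let $\chi$ be any character of $U$, and put $\psi=\phi/\chi$ on $U_\mu$. With all sums over $U_\mu$,

$$\sum_u\psi(u)\cdot\sum_u\psi(u)^{-1}=\sum_{v,u}\frac{\psi(vu)}{\psi(u)}=\sum_v\frac{\psi(v)}{\psi(1)}\sum_u\beta(v,u)=|U_\mu|\ne0.$$

The first factor equals $|U|\,w_\mu(\chi)$. So $w_\mu(\chi)\ne0$, and $\chi$ is the character of some column. $\square$

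*Proof of Lemma 10 for finite fields.* By Lemma 16, $M$ has at most $|U|\le d$ distinct rows.

Let $N$ be the intersection of the subgroups $U_\mu$ over all expressible unary $\mu$ with $\phi_\mu(1)\ne0$. Finitely many $\mu$ suffice to define $N$, so the equivalence relation $u_{\mathbf x}/u_{\mathbf x'}\in N$ on $X$ is expressible. We claim that it is equality of rows.

Otherwise one of its classes, which is expressible by pinning, contains distinct rows. Apply Lemma 4 to this class, and divide all resulting rows by one of them. We obtain a normalized block $M'$ on $A\times B$, with $A\subseteq D$, whose row group $U'$ is a nontrivial subgroup of $N$.

Let $V'$ be the row group of the transpose of $M'$. Lemma 16 applies to both matrices. Counting distinct rows and columns, we get

$$\#\text{columns}=|U'|\ge\#\text{rows}=|V'|\ge\#\text{columns}.$$

So every element of $U'$ is a row. After repeated rows and columns are deleted, $M'$ is the character table of $U'$.

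By nondegeneracy, choose $\nu$ with nonzero sum on each class of equal rows, and $\mu$ with nonzero sum $w(\chi)$ on each class of equal columns. Consider the expressible function

$$Q(y,y')=\sum_{a\in A}\nu(a)\,M'(a,y)/M'(a,y').$$

It depends only on the column classes of $y$ and $y'$. The resulting matrix $\mathbf Q$, indexed by the characters of $U'$, is invertible, being a product of two character tables and an invertible diagonal matrix.

Let $\mathbf W=\mathrm{diag}(w(\chi))$, and let $j$ be the order of $\mathbf{QW}$, which is finite because $K$ is finite. A path of $j$ copies of $Q$, with $\mu$ on the inner vertices, has matrix $(\mathbf{QW})^{j-1}\mathbf Q=\mathbf W^{-1}$. Identifying its ends expresses $y\mapsto1/w(\chi_y)$, where $\chi_y$ is now taken on $U'$.

Thus $\mu'(y)=\mu(y)/w(\chi_y)$ is expressible. For $u\in U'$ we have $\phi_{\mu'}(u)=\sum_\chi\chi(u)$, summed over all characters of $U'$. This is nonzero for $u=1$ and zero otherwise, contradicting $U'\subseteq N$. $\square$

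*Proof of Corollary 1.* The language violates the Torsion condition over $\mathbb Q$. So some integer gadget function has a $2\times2$ submatrix with exactly one zero, or with a cross ratio that is not a root of unity. For all but finitely many primes $p>d$, its reduction has exactly one zero, or a cross ratio of order greater than $d$. Under Rectangularity, Lemma 16 bounds the order of every such cross ratio by $d$. So Rectangularity fails modulo $p$, and Lemma 8 applies. $\square$

**Example.** On the domain $\{0,1,1'\}$, let $R(x,y,z)$ hold when an even number of its arguments are nonzero. The normalized block of $\sum_zR(x,y,z)$ has entries $1$ and $1/4$, and two distinct columns. So exact counting is #P-hard. By Lemmas 8 and 16, counting is also hard modulo every prime $p\ge7$.

On the other hand, $Z(I)$ is the sum of $2^{|\mathbf x|}$ over the solutions of a linear system over $\mathbb F_2$. Modulo $5$, the weight $2$ is a square root of $-1$, and the sum can be computed in polynomial time by the algorithm for affine functions in [10].

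# 7 Deciding the Torsion Condition

## 7.1 Proof of Theorem 2

Let $K\subset\mathbb C$ be a number field that contains the weights and is closed under conjugation.

**Equivalence of (a) and (b).** We recall the conditions of [7, Section 3.1]. Purification applies to gadget functions a twist $\tau$ whose nonzero values are positive rationals times roots of unity, and for which $|\tau(c)|=1$ exactly when $c$ is a root of unity.

- *Block Orthogonality* concerns any two rows of a purified function whose supports overlap. They must have proportional absolute values. They must also be either proportional, or orthogonal on each level set of the absolute value.
- The *Mal'tsev* condition asks for a common Mal'tsev polymorphism of the supports of all gadget functions $G$ and of the relations $\Omega_G$, which join proportional nonzero rows.
- *Type Partition* asks that any two prefixes of equal length extend into equal or disjoint sets of $\Omega_G$-classes.

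Proportionality of the purified absolute values is exactly the Torsion condition, so (a) implies (b).

Assume (b), and hence Rectangularity. A purified function $G$ is expressible, so Lemma 13 gives the proportionality of absolute values. For two non-proportional rows $\mathbf x,\mathbf x'$ with the same support, use the vanishing of (4) with the positive weights $\mu=G(\mathbf x,*)^{ej}$, $j\ge1$. A Vandermonde argument shows that $G(\mathbf x,y)/G(\mathbf x',y)$ sums to zero on each level set of $|G(\mathbf x,*)|$. This is Block Orthogonality.

The other two conditions follow, as Liu and Meng [19] first showed. Here one can see it directly. The relation $\Omega_G$ is the support of $\sum_yG(\mathbf x,y)/G(\mathbf x',y)$, so Lemma 9 gives the Mal'tsev condition. Projecting $\mathbf x$ to a prefix leaves a relation closed under $m$, and its rectangularity is Type Partition.

**An identity equivalent to (b).** Let $\mathcal F^+$ consist of $\mathcal F$, the conjugates of its functions, and EQ. We claim that (b) holds exactly when

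$$|G(\mathbf a,\mathbf c)|^2\,|G(\mathbf a,\mathbf c')|\,|G(\mathbf b,\mathbf c')|=|G(\mathbf a,\mathbf c)|\,|G(\mathbf a,\mathbf c')|^2\,|G(\mathbf b,\mathbf c)|\tag{6}$$

for all $G\in\mathcal W_{\mathcal F^+}$, all divisions of its variables into two groups, and all $\mathbf a,\mathbf b,\mathbf c,\mathbf c'$.

These identities say that each such matrix is rectangular and has cross ratios of absolute value one. So (b) implies them, by Lemmas 7, 9 and 13.

Conversely, assume (6), and let rows $\mathbf a,\mathbf b$ of a gadget function $G$ have the same nonempty support. For $k\ge1$, the function

$$H_k(\mathbf x,\mathbf x')=\sum_y\Bigl(G(\mathbf x,y)\,\overline{G(\mathbf x',y)}\Bigr)^k$$

belongs to $\mathcal W_{\mathcal F^+}$. The power sums of a nonempty list of nonzero complex numbers cannot all vanish, so $H_k(\mathbf a,\mathbf b)\ne0$ for some $k$. Then (6) gives $|H_k(\mathbf a,\mathbf b)|^2=H_k(\mathbf a,\mathbf a)H_k(\mathbf b,\mathbf b)$. By the equality case of Cauchy–Schwarz, the entrywise $k$th powers of the two rows are proportional. Their cross ratios are therefore $k$th roots of unity, which proves (b).

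**Equivalence of (6) and (c).** The passage from identities to automorphisms of a power goes back to Lovász [20]. It was used for this purpose in [11, 9], and for complex weights in [19], building on [21]. The gain here is that one fixed power suffices.

If a gadget defines $G$ over $\mathcal F^+$, then replacing each constraint $f$ by $f^*$ defines $G^*$, because sums over $D^8$ factor by coordinates. Applying brackets coordinatewise, the squares of the two sides of (6) are

$$G^*\bigl([\mathbf a,\mathbf a,\mathbf a,\mathbf b],[\mathbf c,\mathbf c,\mathbf c',\mathbf c']\bigr)\qquad\text{and}\qquad G^*\bigl([\mathbf a,\mathbf a,\mathbf a,\mathbf b],[\mathbf c,\mathbf c',\mathbf c',\mathbf c]\bigr).$$

A permutation as in (c) preserves the language $\mathcal H=\{f^*:f\in\mathcal F^+\}$, since $(\overline f)^*=\overline{f^*}$ and $\mathrm{EQ}^*$ is equality. Hence it preserves $G^*$, and (6) follows.

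Conversely, assume (6). Let $\mathbf s$ list the $2d^2$ points $[a,a,a,b]$ and $[a,a,b,b]$, and let $\mathbf t$ list their prescribed images. Then $G^*(\mathbf s)=G^*(\mathbf t)$ for every $G\in\mathcal W_{\mathcal F^+}$ of arity $2d^2$. Let $N(\mathbf z)$ count the automorphisms of $\mathcal H$ that send $\mathbf s$ to $\mathbf z$. By Lemma 1, with equality constraints tying the images of $\mathbf s$ to $\mathbf z$, the function $N$ is a linear combination of such functions $G^*$. Therefore $N(\mathbf t)=N(\mathbf s)\ge1$, which is (c).

**Complexity.** The input lists the elements of $D$ and, for each function, either its table or its nonzero entries. Each weight may be given separately, by its minimal polynomial and an isolating rectangle.

If $f$ has $s$ nonzero entries, then $f^*$ has $s^8$. Each is a product of eight input numbers or their conjugates, so two entries can be compared in polynomial time. Form the relational structure on $D^8$ with one relation for each $f$ and each nonzero value of $f^*$. Statement (c) asks for an isomorphism between two copies of this structure, one marked by $\mathbf s$ and one by $\mathbf t$. This is in NP, and the standard incidence encoding reduces it to graph isomorphism. $\square$

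## 7.2 Finite Fields

Over a finite field, the Torsion condition is the identity

$$G(\mathbf a,c)G(\mathbf a,c')G(\mathbf b,c)=G(\mathbf a,c)G(\mathbf a,c')G(\mathbf b,c)\,G(\mathbf b,c')^{q-1}.$$

Identifying row variables with the same pair $(a_i,b_i)$ bounds the arity by $d^2+1$. The two sides are values of one gadget in two product languages, on the domains $D^3$ and $D^{q+2}$.

In either language, group the assignments to the summed variables by their pattern of equalities. This writes the value of the gadget as a sum, over all ways of identifying summed variables, of sums over injective assignments. An injective sum is zero if more than $d^{q+2}$ summed variables remain. Otherwise, by Möbius inversion, it is an integer combination of values of gadgets with at most $d^{q+2}$ summed variables. The combination is the same in both languages.

So it suffices to test gadgets with at most $d^{q+2}$ summed variables. Since $f^q=f$, no constraint needs to be repeated $q$ times, and only finitely many gadgets remain. This completes the proof of Theorem 1. $\square$

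# 8 Conclusions

A single condition determines the complexity of #CSP over number fields, over finite fields of characteristic greater than $d$, and for conservative languages over every finite field. It also does so in characteristic $d$, unless an automorphism of order $d$ makes the problem trivial. Over the complex numbers, it can be tested with one instance of graph isomorphism.

We have not settled degenerate languages in characteristic $p<d$. These need a different criterion, even when there are no nontrivial automorphisms. For example, let $K=\mathbb F_2$ and $D=\mathbb F_2^2$. Take the relation $x+y+z=0$, all the $\delta_a$, and the binary relation saying that at least one of the two second coordinates is $1$. The last relation is not rectangular, yet the problem is tractable. If the linear constraints have a nontrivial kernel, the first coordinates contribute an even factor. Otherwise there is at most one candidate solution, which can be checked directly.

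It also remains open whether the test in Theorem 2 can be carried out in polynomial time when the domain is part of the input.

# References

[1] L. Babai. Graph isomorphism in quasipolynomial time. STOC 2016.

[2] A. Bulatov. The complexity of the counting constraint satisfaction problem. *J. ACM* 60(5), 2013.

[3] A. Bulatov and V. Dalmau. A simple algorithm for Mal'tsev constraints. *SIAM J. Comput.* 36, 2006.

[4] A. Bulatov and V. Dalmau. Towards a dichotomy theorem for the counting constraint satisfaction problem. *Inform. Comput.* 205, 2007.

[5] A. Bulatov and A. Kazeminia. Complexity classification of counting graph homomorphisms modulo a prime number. STOC 2022.

[6] A. Bulatov and A. Kazeminia. Modular counting over 3-element and conservative domains. arXiv:2510.09950.

[7] J.-Y. Cai and X. Chen. Complexity of counting CSP with complex weights. *J. ACM* 64(3), 2017. Numbering refers to arXiv:1111.2384.

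[8] J.-Y. Cai, X. Chen and P. Lu. Graph homomorphisms with complex values: a dichotomy theorem. *SIAM J. Comput.* 42, 2013.

[9] J.-Y. Cai, X. Chen and P. Lu. Nonnegative weighted #CSP: an effective complexity dichotomy. *SIAM J. Comput.* 45, 2016.

[10] J.-Y. Cai, P. Lu and M. Xia. The complexity of complex weighted Boolean #CSP. *J. Comput. System Sci.* 80, 2014.

[11] M. Dyer and D. Richerby. An effective dichotomy for the counting constraint satisfaction problem. *SIAM J. Comput.* 42, 2013.

[12] J. Faben. The complexity of counting solutions to generalised satisfiability problems modulo $k$. arXiv:0809.1836.

[13] J. Faben and M. Jerrum. The complexity of parity graph homomorphism: an initial investigation. *Theory of Computing* 11, 2015.

[14] R. Freese and M. Valeriote. On the complexity of some Maltsev conditions. *Internat. J. Algebra Comput.* 19, 2009.

[15] R. Graham and B. Rothschild. Ramsey's theorem for $n$-parameter sets. *Trans. Amer. Math. Soc.* 159, 1971.

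[16] H. Guo, S. Huang, P. Lu and M. Xia. The complexity of weighted Boolean #CSP modulo $k$. STACS 2011.

[17] A. Kazeminia and A. Bulatov. Modular counting CSP: reductions and algorithms. arXiv:2501.04224.

[18] R. Ladner. On the structure of polynomial time reducibility. *J. ACM* 22, 1975.

[19] C. Liu and B. Meng. From Block Orthogonality to decidability in complex-weighted counting CSP. arXiv:2608.14845.

[20] L. Lovász. Operations with structures. *Acta Math. Acad. Sci. Hungar.* 18, 1967.

[21] B. Young. Equality on all #CSP instances yields constraint function isomorphism via interpolation and intertwiners. arXiv:2211.13688.

[22] Y. Zhou. A dichotomy for complex-valued Holant problems on every finite domain. arXiv:2612.25884.
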